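# Cichoń's diagram for a large continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which regular cardinals can be forced to be the values of the ten entries of Cichoń's diagram. Besides the familiar relations there are two restrictions, and every assignment obeying them is realized by a c.c.c. forcing. The restrictions are necessary for values below $\aleph_\omega$, and in all c.c.c. extensions of models of GCH. In particular, Cichoń's maximum is consistent with $\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal M)$. The forcing is defined from a generic probability measure.

## Annotated content

§0 Introduction

§1 Systems

[We list eight types of generic real, say which real is to be generic over which, and state the realization theorem 1.6.]

§2 A generic measure

[An auxiliary iteration adds a measure on a product of Polish spaces. The sets forced to be null form the ideal which defines our forcing.]

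§3 Plans

[We replace conditions by finite descriptions of them, and prove a comparison claim (3.3).]

§4 Each coordinate solves its problems

[We check the eight kinds of genericity.]

§5 The c.c.c.

[This is the main argument.]

§6 On Cichoń's diagram

[We derive the two restrictions and prove Theorem 0.1.]

## §0 Introduction

Finite support iterations add Cohen reals at limit stages, and countable support iterations leave the continuum at most $\aleph_2$. Shelah [Sh] looked for long iterations with neither defect. One of his aims was to start with many random reals, go on adding dominating reals, and keep most of the original reals random over any given new real. He achieved this for a restricted class of null sets. Behind this aim is the question of which values the entries of Cichoń's diagram can take together:

$$
\begin{array}{ccccccc}
\mathrm{cov}(\mathcal N)&\to&\mathrm{non}(\mathcal M)&\to&\mathrm{cof}(\mathcal M)&\to&\mathrm{cof}(\mathcal N)\\
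&&\uparrow&&\uparrow&&\\
\uparrow&&\mathfrak b&\to&\mathfrak d&&\uparrow\\
&&\uparrow&&\uparrow&&\\
\mathrm{add}(\mathcal N)&\to&\mathrm{add}(\mathcal M)&\to&\mathrm{cov}(\mathcal M)&\to&\mathrm{non}(\mathcal N)
\end{array}
$$

An arrow means $\le$. Moreover $\mathrm{add}(\mathcal M)=\min\{\mathfrak b,\mathrm{cov}(\mathcal M)\}$ and $\mathrm{cof}(\mathcal M)=\max\{\mathfrak d,\mathrm{non}(\mathcal M)\}$. For the values $\aleph_1,\aleph_2$ there are no other restrictions [BJ, Ch. 7].

Goldstern, Kellner and Shelah [GKS] obtained *Cichoń's maximum*, in which $\aleph_1$, $2^{\aleph_0}$ and the eight independent entries are distinct. A second order was obtained in [KST], and the large cardinals were removed in [GKMS]. These models satisfy $\mathrm{non}(\mathcal M)<\mathrm{cov}(\mathcal M)$.

Much less was known about the opposite inequality. Creature forcing gives five values with $\mathfrak d=\aleph_1$ [FGKS]. Brendle [Br], answering a question of Miller, forced $\aleph_1<\mathrm{cov}(\mathcal M)=\mathrm{non}(\mathcal N)<\mathrm{cov}(\mathcal N)=\mathrm{non}(\mathcal M)$.

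Call an assignment of uncountable regular cardinals to the ten entries *admissible* if it obeys the arrows, the two equations, and:

$(*)_1$ if $\mathrm{non}(\mathcal N)<\mathfrak b$ then $\mathrm{cov}(\mathcal M)\le\mathrm{cov}(\mathcal N)$;

$(*)_2$ if $\mathfrak d<\mathrm{cov}(\mathcal N)$ then $\mathrm{non}(\mathcal N)\le\mathrm{non}(\mathcal M)$.

**0.1 Theorem.** 1) Let an admissible assignment be given, and let $\lambda=\lambda^{\aleph_0}$ be at least its largest value. Then some c.c.c. forcing forces this assignment and $2^{\aleph_0}=\lambda$.

2) $(*)_1$ is a theorem of ZFC. So is $(*)_2$, under the assumption that $[\mathrm{non}(\mathcal M)]^{\le\mathfrak d}$ has cofinality at most $\mathrm{non}(\mathcal M)$.

Part 2 is a short deduction from results in [BS]. The work is in part 1, which needs no large cardinals and no further cardinal arithmetic.

**0.2 Conclusion.** 1) An assignment of cardinals $\aleph_n$ $(0<n<\omega)$ to the ten entries is consistent with ZFC iff it is admissible.

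2) Under GCH, an assignment of uncountable regular cardinals can be forced by a c.c.c. forcing iff it is admissible.

3) Of the 61 orders for Cichoń's maximum allowed by the arrows, exactly 57 are consistent with $2^{\aleph_0}<\aleph_\omega$. Each of these can be forced with arbitrary regular values. One of them is
$$\aleph_1<\mathrm{add}(\mathcal N)<\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal N)<\mathrm{cov}(\mathcal N)<\mathfrak b<\mathfrak d<\mathrm{non}(\mathcal M)<\mathrm{cof}(\mathcal N)<2^{\aleph_0}.$$

We add reals $r_i$, each generic in a suitable sense over a prescribed set of the others. The prescription has cycles, so it cannot be followed one real at a time. Instead an auxiliary forcing, which collapses cardinals, adds a joint probability distribution for all the $r_i$. We then force over the ground model with the Baire sets modulo those forced to have probability zero.

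The main difficulty is the c.c.c. in the presence of the localizing reals, which make $\mathrm{add}(\mathcal N)$ large and $\mathrm{cof}(\mathcal N)$ small. It is dealt with in §5.

Several ideas are borrowed. Computing the entries from a product of regular cardinals comes from [GKMS]. Adding partial generics while keeping the other random reals random over them is the theme of [Br]. Dominating reals with restricted memory go back to Hechler [He]. Evaluating a generic function at a random argument is suggested by Pawlikowski [Pa].

As in [Sh], $p\le q$ means that $q$ is stronger. "Generic" means generic over $\mathbf V$, "distance" between distributions means total variation distance, and $\mathbb E$ denotes expectation.

## §1 Systems

**1.1 Definition.** A *slalom* is an element of $\prod_n[\omega]^{\le n}$. Let $\langle U_{n,m}:m<\omega\rangle$ list the clopen subsets of ${}^\omega2$ of measure at most $2^{-n}$. For $x\in{}^\omega\omega$ put $\mathrm{nul}(x)=\bigcap_k\bigcup_{n\ge k}U_{n,x(n)}$. These sets form a base of the null ideal.

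A *type* $T$ specifies problems and their solutions. Let $\mathfrak b(T)$ be the least number of problems with no common solution. Let $\mathfrak d(T)$ be the least size of a set containing a solution of every problem. In the following four types the problems are the $x\in{}^\omega\omega$; for the last two columns see [BJ, Ch. 2].

| $T$ | $y$ solves $x$ when | $\mathfrak b(T)$ | $\mathfrak d(T)$ |
|---|---|---|---|
| loc | $y$ is a slalom and $x(n)\in y(n)$ for almost all $n$ | $\mathrm{add}(\mathcal N)$ | $\mathrm{cof}(\mathcal N)$ |
| dom | $x(n)\le y(n)$ for almost all $n$ | $\mathfrak b$ | $\mathfrak d$ |
| ed | $x(n)\ne y(n)$ for almost all $n$ | $\mathrm{non}(\mathcal M)$ | $\mathrm{cov}(\mathcal M)$ |
| ran | $y\in{}^\omega2\setminus\mathrm{nul}(x)$ | $\mathrm{cov}(\mathcal N)$ | $\mathrm{non}(\mathcal N)$ |

Their duals are called esc, unb, eq and null, respectively. In the dual type, $x$ solves $y$ iff $y$ does not solve $x$ in the original type. Duality exchanges $\mathfrak b(T)$ and $\mathfrak d(T)$.

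**1.2 Hypothesis.** $\Theta$ is a finite set. For each type $T$, $\mathcal K_T$ is a family of nonempty subsets of $\Theta$, and:

(a) $\mathcal K_{\rm loc}=\{\Theta\}$, and $\mathcal K_{\rm dom}$ has a single member $D$;

(b) every member of $\mathcal K_{\rm unb}\cup\mathcal K_{\rm eq}$ meets $D$;

(c) every member of $\mathcal K_{\rm null}$ meets every member of $\mathcal K_{\rm ran}$;

(d) if $K\in\mathcal K_{\rm eq}$ and $K'\in\mathcal K_{\rm ed}\cup\mathcal K_{\rm ran}$, then $K'\subseteq K$ or $K\cap K'\cap D\ne\emptyset$.

We fix $\theta_*\in D$ and an ordinal $\gamma_*$.

**1.3 Definition.** 1) A *system* is a set $I$ of *coordinates* with strict partial orders $<_\theta$ for $\theta\in\Theta$. Each $i\in I$ has a type $T$, a set $K_i\in\mathcal K_T$ and a rank $\mathrm{rk}(i)<\gamma_*$. We demand that $j<_{\theta_*}i$ implies $\mathrm{rk}(j)<\mathrm{rk}(i)$.

2) A coordinate is a *localizer* if its type is loc. It is *upper* if its type is loc or dom, and *basic* otherwise. It is *noisy* if its type is ed or ran.

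3) Put
$$S_i=\begin{cases}\{j\ne i:\ i\not<_\theta j\text{ for all }\theta\in K_i\}&\text{if $i$ is noisy},\\ \{j:\ j<_\theta i\text{ for all }\theta\in K_i\}&\text{otherwise.}\end{cases}$$

4) $Y\subseteq I$ is *closed* if $S_k\subseteq Y$ for every upper $k\in Y$.

**1.4 Observation.** 1) If $a\in S_i$ is a localizer, then $S_a\subseteq S_i$.

2) If $k$ is upper and $j\in S_k$, then $\mathrm{rk}(j)<\mathrm{rk}(k)$.

3) If $i$ has type null, $\xi$ has type ran and $i\in S_\xi$, then $\xi\notin S_i$.

4) If $i$ has type unb or eq, there is a closed $Y\supseteq S_i$ with $i\notin Y$. For type eq we can add: if $\xi\in Y$ is noisy and $i\in S_\xi$, then $S_i\subseteq S_\xi$.

*Proof.* Parts 1–3 follow from transitivity and 1.2(a),(c). For part 4 take $Y=\{j:j<_\theta i\text{ for all }\theta\in K_i\cap D\}$. If $\xi\in Y$ and $i\in S_\xi$, then $K_\xi\cap K_i\cap D=\emptyset$. So $K_\xi\subseteq K_i$ by 1.2(d), and transitivity gives $S_i\subseteq S_\xi$. $\square$

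Systems can be *freely amalgamated* over a common subsystem $C$. For $i,j\notin C$ in different factors, put $i<_\theta j$ iff $i<_\theta b<_\theta j$ for some $b\in C$.

**1.5 Claim.** Every system is a subsystem of a system $I$ such that:

(a) every countable system extending a countable $C\subseteq I$ embeds into $I$ over $C$;

(b) every isomorphism between countable subsystems of $I$ extends to an automorphism.

*Proof.* Systems are closed under amalgamation and unions of chains. By alternately amalgamating on the domain and range sides $\omega$ times, any set of partial isomorphisms extends to automorphisms of a larger system. Build a chain of length $\omega_1$. At each stage realize all countable extensions, extend all countable partial isomorphisms, and extend the automorphisms chosen earlier. $\square$

Each coordinate $i$ has a Polish space of possible solutions. A *Baire set* or *Baire function* on the product of these spaces is a Borel one depending on a specified countable set of coordinates, its *support*. These are always coded in $\mathbf V$, and are reinterpreted in extensions.

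**1.6 Theorem.** For every system $I_0$ there is a c.c.c. forcing, of size at most $(|I_0|+2)^{\aleph_0}$, adding $\bar r=\langle r_i:i\in I_0\rangle$ such that:

(a) every real of the extension is $F(\bar r)$ for some Baire function $F$;

(b) if $F$ has support in $S_i$ and its values are problems of the type of $i$, then $r_i$ solves $F(\bar r)$.

For §§2–5 fix $I\supseteq I_0$ as in 1.5.

## §2 A generic measure

**2.1 Definition.** 1) A *node* is a pair $(j,n)\in I\times\omega$. Its possible values are the functions from ${}^n2$ to $2$ if $j$ has type ran, and the natural numbers otherwise. A *block* on a finite set of nodes is a distribution on the assignments of values to them, with finite support and rational weights.

2) The nodes of a basic $j$ *continue* a string $s$ of length $n$ as follows. We append the value of $(j,n)$, or, for type ran, that value applied to $s$. Then we repeat with the next node.

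3) A *frame* is a triple $\mathbf f=(u,h,\varepsilon)$, where $u\subseteq I$ is finite, $h:I\to\omega$ vanishes off $u$, and the *tolerance* $\varepsilon\in(0,1]$ is rational. Its set of nodes is $W_{\mathbf f}=\{(j,n):n<h(j)\}$.

4) Let $\mathbf f,\mathbf f'$ be frames with $u\subseteq u'$, $h\le h'$ and $\varepsilon'\le\varepsilon$. Let $\rho$ be a block on $W_{\mathbf f'}\setminus W_{\mathbf f}$, let $t$ have law $\rho$, and let $\xi$ be noisy. The *observation* for $\xi$ is $O=t\restriction(S_\xi\times\omega)$. The *cost* $c_\xi(\rho)$ is defined as follows.

- For type ed, it is the maximum, over functions $f_n$, of the probability that $t(\xi,n)=f_n(O)$ for some $n\in[h(\xi),h'(\xi))$.
- For type ran, let $X_s$ be the string which $t$ appends to $s\in{}^{h(\xi)}2$, and let $X=\langle X_s\rangle_s$. The cost is the distance between the laws of $(X,O)$ and $(X^*,O)$, where $X^*$ is uniform and independent of $O$.

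5) Such a $\rho$ is a *step* from $\mathbf f$ to $\mathbf f'$ if $c_\xi(\rho)+\varepsilon'\le\varepsilon$ for every noisy $\xi\in u$.

**2.2 Observation.** 1) The cost of a product of consecutive blocks is at most the sum of their costs.

2) The cost does not increase if $O$ is replaced by a function of $O$ and of independent randomness.

3) Changing the joint law of $O$ and the nodes of $\xi$ by distance $\delta$ changes the cost by at most $2\delta$.

4) On any given nodes there are blocks with independent nodes and arbitrarily small costs.

*Proof.* For part 1 and type ran, note that distinct strings have distinct continuations. So two independent uniform families $X$ combine to a uniform family. For part 4, use uniform functions for type ran, and uniform distributions on large sets for type ed. The rest is immediate. $\square$

**2.3 Definition.** $\mathbb S_0$ consists of the pairs $(\nu,\mathbf f)$ with $\nu$ a block on $W_{\mathbf f}$. We let $(\nu,\mathbf f)\le(\nu',\mathbf f')$ iff $\nu'=\nu\otimes\rho$ for a step $\rho$ from $\mathbf f$ to $\mathbf f'$. The weakest condition has the *trivial frame* $(\emptyset,0,1)$.

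A generic $G_0\subseteq\mathbb S_0$ gives a probability law for an assignment to all nodes. The frames occurring in $G_0$ are its *cuts*. The nodes inside a cut are independent of those outside it.

**2.4 Definition.** 1) A localizer $a$ *reads* the nodes of $S_a\cup\{a\}$. An *input* for $a$ consists of a natural number, the *seed*, and an assignment to these nodes.

A *rule of level $n$* for $a$ is a function in $\mathbf V$ of the seed and finitely many of these nodes, with values in $[\omega]^{\le n}$. For type dom, a rule is just a natural number.

2) A *label* for $a$ at $\mathbf f$ consists of a seed and an assignment to the nodes of $W_{\mathbf f}$ which $a$ reads. The labels form a countably infinite set.

3) A *history* at $\mathbf f$ is a function $z\in\mathbf V$ which gives each basic $j$ a string of length $h(j)$, binary for type ran, and gives each localizer a label. No agreement between these values is required.

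An assignment $t$ on $W_{\mathbf f'}\setminus W_{\mathbf f}$ gives a history $z^\frown t$ at $\mathbf f'$, by continuing the strings and enlarging the labels. Let $z_\emptyset$ be the history at the trivial frame with all seeds $0$.

4) Suppose we have $G_0$, and a sequence $g_k$ of rules, one of each level, for every upper $k$. For a history $z$ at a cut $\mathbf f$, sample the nodes outside $W_{\mathbf f}$ and define $\bar r$ as follows.

- For basic $j$, $r_j$ is the continuation of $z(j)$.
- For type dom, $r_k=g_k$.
- For a localizer, $r_a(n)$ is $g_a(n)$ applied to $z(a)$ and the sampled nodes.

Let $\mu^z$ be the law of $\bar r$.

If two cuts are linked by the step $\rho$, then
$$\mu^z=\mathbb E_{t\sim\rho}\,\mu^{z^\frown t}.\tag{1}$$
The marginal of $\mu^z$ on $A\subseteq I$ depends only on $G_0$, on $z\restriction A$ and on the $g_k$ for $k\in A$. By 1.4(1), $\bar r\restriction S_i$ is a function of the sampled nodes of $S_i$. Hence:

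$(\dagger)$ under $\mu^z$, an integer-valued Baire function supported in $S_i$ agrees, with probability as near to $1$ as we wish, with a function in $\mathbf V$ of finitely many sampled nodes of $S_i$.

**2.5 Definition.** 1) A *requirement* for an upper $k$ at $\mathbf f$ is a triple $(z,F,\bar\zeta)\in\mathbf V$. Here $z$ is a history at $\mathbf f$, $F$ is a Baire function into ${}^\omega\omega$ supported in $S_k$, and $\bar\zeta$ is a sequence of positive *thresholds*.

Let $\mathrm{miss}_k(F,n)$ be the event $F(\bar r)(n)\notin r_k(n)$, or for type dom the event $F(\bar r)(n)>r_k(n)$. The requirement is *met at level $n$* if $\mu^z(\mathrm{miss}_k(F,n))\le\zeta_n$.

2) Let $\Gamma$ be a finite set of requirements for a localizer $a$ at one frame. Its *load* is the maximum, over labels $e$, of the number of distinct pairs $(F,z\restriction\mathrm{supp}F)$ coming from members of $\Gamma$ with $z(a)=e$. For type dom the load is $0$.

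3) A condition in $\mathbb Q_k$ is given by a finite sequence $s$ of rules and a finite set $\Gamma$ of requirements at a cut, of load at most $\ell g(s)$. It is the set of all $g_k\supseteq s$ which meet $\Gamma$ at all levels $n\ge\ell g(s)$. Smaller sets are stronger.

4) $\mathbb S$ is the finite support iteration which starts with $\mathbb S_0$ and then, for each $\gamma<\gamma_*$, forces with the finite support product of the $\mathbb Q_k$ with $\mathrm{rk}(k)=\gamma$. This is well defined by 1.4(2).

**2.6 Claim.** 1) If $n$ is at least the load of $\Gamma$, some rule of level $n$ meets $\Gamma$.

2) Replacing each $(z,F,\bar\zeta)$ by all its continuations $(z^\frown t,F,\bar\zeta)$ to a later cut strengthens a condition and does not increase the load. Here $t$ ranges over the support of the step.

3) The generic filter on $\mathbb Q_k$ consists of the conditions containing the generic sequence $g_k$. Every requirement at a cut is met at almost all levels.

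*Proof.* 1) For type dom take a large number. For a localizer, approximate each $F(\bar r)(n)$ by $(\dagger)$. On the label $e$, output the set of approximations belonging to $e$.

2) Use (1). The label $(z^\frown t)(a)$ determines $z(a)$, and determines $t$ on all nodes relevant to $F$.

3) Two conditions containing a common sequence are compatible: take a long initial segment of it, and continue both sets of requirements to a common cut. Likewise, any requirement can be added after lengthening $s$. $\square$

**2.7 Claim.** Each of the following operations takes a generic for $\mathbb S$ to a generic:

(a) replacing the block $\nu$ of some $(\nu,\mathbf f)\in G_0$ by another block on $W_{\mathbf f}$, keeping the later steps and all rules;

(b) changing finitely many rules;

(c) permuting the labels of each localizer at a given cut, by a family of permutations from $\mathbf V$, and transforming the rules accordingly;

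(d) applying an automorphism of $I$.

*Proof.* We check by induction along the iteration that the iterands correspond on dense subsets. By 2.6(2) we may use only requirements at sufficiently late cuts.

In (a), the two cones of $\mathbb S_0$ are isomorphic, and the measures $\mu^z$ at later cuts do not change.

In (b) it suffices to change one rule. Exchanging two rules of level $n$ is an automorphism on the conditions of $\mathbb Q_k$ with $\ell g(s)>n$. At a cut containing the nodes used by both rules, $r_k(n)$ is constant under each $\mu^z$, both before and after the change. So a requirement of a later iterand translates into an equivalent one, by substituting the appropriate constant in $F$. This works in both directions and does not increase the load.

In (c) and (d), transform the histories and the functions $F$ along with the rules. In (c), use the induced permutations of labels at later cuts. $\square$

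**2.8 Definition.** $\mathcal I$ is the family of Baire sets $B$ such that $\Vdash_{\mathbb S}\mu^{z_\emptyset}(B)=0$. It is a proper $\sigma$-ideal in $\mathbf V$. Let $\mathbb P$ be the algebra of Baire sets supported in $I_0$, modulo $\mathcal I$.

The forcing $\mathbb S$ serves only to define $\mathcal I$, so it does not matter that it collapses cardinals.

## §3 Plans

**3.1 Definition.** 1) A *plan* $P$ consists of a frame $(u,h,\varepsilon)$, a finite set $Z_P$ of histories at it, and a set of *active* upper coordinates in $u$. For each active $k$ it also gives:

- a length $\ell_k$;
- for each $z\in Z_P$, a *trunk* $\mathrm{tr}_k(z)$, which is a possible value of $r_k\restriction\ell_k$; it depends only on $z(k)$, and for type dom it is constant;
- a finite set $\Gamma_k$ of requirements with histories in $Z_P$, of load at most $\ell_k$.

2) $P$ has *room* $N$ if $N\cdot\mathrm{load}(\Gamma_k)\le\ell_k$ for all active $k$. A set $A\subseteq I$ *carries* $P$ if it contains $u$ and the supports of all the requirements.

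3) A generic *obeys* $P$ if the frame of $P$ is a cut and, for each active $k$:

- $r_k$ extends $\mathrm{tr}_k(z)$ almost surely under $\mu^z$, for every $z\in Z_P$;
- $\Gamma_k$ is met at all levels $n\ge\ell_k$.

4) A *fact* is an inequality $\sum_{l<n}c_l\,\mu^{z_l}(B_l)\le c$, with $z_l\in Z_P$, Baire sets $B_l$, and real coefficients in $\mathbf V$. It is *supported in* $A$ if all the $B_l$ are. We say that $P$ *forces* a statement if it holds for every generic obeying $P$.

By 2.7(c),(d), this notion is invariant under automorphisms of $I$ and permutations of labels. So when defining a plan we may use any objects as labels.

**3.2 Claim.** Let $P$ be a plan with frame $\mathbf f$.

1) If $\nu$ is a block on $W_{\mathbf f}$ and $\rho$ is a step from $\mathbf f$ to $\mathbf f'$, then some generic containing $(\nu\otimes\rho,\mathbf f')$ obeys $P$.

2) Suppose $Y$ is closed, $\mathbf f$ is a cut of $G$, and $G$ satisfies the demands of $P$ at the active coordinates in $Y$. Then changing finitely many rules outside $Y$ makes $G$ obey $P$.

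3) Suppose finitely many given facts hold for some generic obeying $P$, and let $N<\omega$. Then there are a plan $P'$ with room $N$ and a step $\rho$ from $\mathbf f$ to its frame such that:

(a) $Z_{P'}$ contains $z^\frown t$ for all $z\in Z_P$ and $t\in\mathrm{supp}\rho$; the trunks of $P'$ at $z^\frown t$ extend those of $P$ at $z$; and $P'$ includes the continuations of the requirements of $P$;

(b) $P'$ forces the given facts and all facts forced by $P$, with $\mu^z$ read as $\mathbb E_{t\sim\rho}\,\mu^{z^\frown t}$.

If no facts are given, we can arrange that each active coordinate of $P'$ has rank at most that of some active coordinate of $P$.

*Proof.* 1) Choose rules which produce the trunks from the labels. Together with the $\Gamma_k$ they form a condition.

2) Treat the active $k\notin Y$ in order of rank. By 2.6(3), only finitely many levels are wrong. Correct them using 2.6(1) and 2.7(b). This affects neither $Y$ nor the coordinates already treated.

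3) Take a condition forcing the given facts and that $P$ is obeyed. Strengthen it, working downwards in rank. At each coordinate add the requirements of $P$, make $s$ at least $N$ times as long as the load and at least as long as the old trunk, and then decide $s$ and $\Gamma$ below that rank. This stops after finitely many stages.

Next enlarge the frame so that it is later than all cuts mentioned and contains all nodes used by the rules. Continue all requirements to it. Call the resulting condition $q$. It defines a plan $P'$ satisfying (a).

Suppose $G$ obeys $P'$. Replace its initial block and its first rules by those of $q$. By 2.7 the result is generic, and the measures $\mu^z$ for $z\in Z_{P'}$ have not changed. So the new generic contains $q$, and (b) follows from (1).

For the last sentence, work in the corresponding initial segment of $\mathbb S$. $\square$

In particular, if $B\notin\mathcal I$, there are a plan $P$, a block $\nu$ on its nodes and a rational $\delta>0$ such that
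$$P\text{ forces }\ \mathbb E_{t\sim\nu}\,\mu^{z_\emptyset{}^\frown t}(B)\ge\delta.\tag{2}$$

The next claim says that facts survive when we take a step and then let the localizers forget information.

**3.3 Claim.** Let $P,Q$ be plans, and let $A$ carry $P$. Suppose a finite probability space carries an assignment $t$ whose law is a step from the frame of $P$ to that of $Q$. Suppose it also carries a random $z^*\in Z_Q$ for each $z\in Z_P$, and:

(a) $z^*(j)=(z^\frown t)(j)$ for basic $j\in A$, and for each localizer $a\in A$ there is a fixed function $\psi_a$ with $z^*(a)=\psi_a((z^\frown t)(a))$;

(b) each $k$ active in $P$ is active in $Q$, and $\mathrm{tr}^Q_k(z^*)$ extends $\mathrm{tr}^P_k(z)$;

(c) if $(z,F,\bar\zeta)\in\Gamma_k^P$, then $(z^*,F,\bar\zeta')\in\Gamma_k^Q$ for some $\bar\zeta'\le\bar\zeta$;

(d) for each such requirement and $\ell^P_k\le n<\ell_k^Q$, $Q$ forces $\mathbb E\,\mu^{z^*}(\mathrm{miss}_k(F,n))<\zeta_n$.

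Then $Q$ forces every fact supported in $A$ which $P$ forces, with $\mu^z$ read as $\mathbb E\,\mu^{z^*}$.

*Proof.* Suppose such a fact fails for some generic obeying $Q$. Its failure and the instances of (d) are finitely many strict inequalities, involving finitely many numbers $\mu^y(B)$ with $y\in Z_Q$. Choose intervals around these numbers so short that the inequalities hold whenever each occurrence of a number is replaced by any point of its interval.

By 3.2(3), extend $Q$ by a step $\rho'$ to a plan $Q'$ which forces the numbers to lie in these intervals. Give $Q'$ room equal to the number of histories $z^\frown t$.

Let $a\in A$ be a localizer. The labels of $a$ in $Q'$ restrict to a finite set $L_a$ of labels at the frame of $Q$. For each label $e$ of the form $(z^\frown t)(a)$, choose a permutation $\pi_{a,e}$ of the labels at that frame with $\pi_{a,e}(\psi_a(e))=e$. As there are infinitely many labels, we can make the sets $\pi_{a,e}[L_a]$ disjoint for distinct $e$.

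For $y=z^\frown t$, let $\pi_y$ act by $\pi_{a,y(a)}$ at the localizers $a\in A$, and trivially elsewhere. The union of the plans $\pi_yQ'$ is a plan: its trunks are well defined by disjointness, and its loads are small enough by the choice of room.

Let $G$ obey this union and contain the block $\nu\otimes\mathrm{law}(t)\otimes\rho'$ at the frame of $Q'$, where $\nu$ is arbitrary. For each $y=z^\frown t$, the generic $\pi_y^{-1}G$ obeys $Q'$. Moreover, $\mu^y$ computed in $G$ agrees on $A$ with $\mu^{z^*}$ computed in $\pi_y^{-1}G$.

Thus $\mu^y$ respects the trunks, requirements and intervals attached to $z^*$, as far as they concern $A$. Averaging by (1), we see that $G$ obeys $P$ and violates the fact. This is a contradiction. $\square$

## §4 Each coordinate solves its problems

**4.1 Lemma.** If $F$ is supported in $S_i$ and its values are problems of the type of $i$, then $\{\bar r:r_i\text{ does not solve }F(\bar r)\}\in\mathcal I$.

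*Proof.* We write $F(n)$ for $F(\bar r)(n)$.

*Case 1: loc or dom.* Apply 2.6(3) to $(z_\emptyset,F,\langle2^{-n}\rangle_n)$, and use Borel–Cantelli.

*Case 2: ed or ran.* There are cuts with $i\in u$ and with arbitrarily small tolerance $\varepsilon$. Every step from such a cut to a later one has cost at most $\varepsilon$ for $i$. Let $z$ be a history at the cut.

For type ed, $(\dagger)$ gives $\mu^z(\exists n\ge h(i)\ \ r_i(n)=F(n))\le\varepsilon$.

For type ran, consider the joint law of $r_i$ and the nodes of $S_i$. It is within $\varepsilon$ of a law in which $r_i$ continues $z(i)$ by fair coins independent of those nodes. So $\mu^z(r_i\in\mathrm{nul}(F))\le\varepsilon$.

Now use (1).

In the remaining cases we must show that there are infinitely many *hits*. A hit at $n$ means $r_i(n)\notin F(n)$ for esc, $r_i(n)>F(n)$ for unb, $r_i(n)=F(n)$ for eq, and $F(\bar r)\in U_{n,r_i(n)}$ for null.

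Let $B$ be the event that there is no hit at any $n\ge n_0$. Suppose $B\notin\mathcal I$, and take $P,\delta$ as in (2), with frame $(u,h,\varepsilon)$. Choose $n\ge\max\{n_0,h(i)\}$ with $2^n\ge|Z_P|$. It suffices to find a generic obeying $P$ in which $\mu^z(B)<\delta$ for all $z\in Z_P$. New nodes of $i$ which we do not mention get the value $0$.

*Case 3: esc.* Take a step in which $(i,n)$ is uniform on more than $n/\delta$ values, and apply 3.2(1). Then $r_i(n)$ is independent of $F(n)$, which has at most $n$ elements.

*Case 4: unb or eq.* List $Z_P$ as $\langle z_l:l<|Z_P|\rangle$, and let $Y$ be as in 1.4(4). Take $G$ obeying $P$ for which $(u,h,\varepsilon/2)$ is a cut. By $(\dagger)$, choose a step $\rho$ from it to a later cut containing the nodes $(i,n+l)$, and functions $f_l$ of the nodes of $S_i$ in $\rho$, such that under $\mu^{z_l}$ the probability of $F(n+l)\ne f_l$ is less than $\delta$.

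Define a new block on the same nodes. Keep the marginal of $\rho$ on the nodes of $Y$. Outside $Y\cup\{i\}$ use independent nodes, with costs below $\varepsilon/2$. For type eq give $(i,n+l)$ the value $f_l$. For type unb give it a constant larger than all values of $f_l$.

For noisy $\xi\in Y$ the cost has not increased, by 1.4(4) and 2.2(2). For $\xi\notin Y$ it is below $\varepsilon/2$. So the new block is a step from the frame of $P$.

Substitute it for $\rho$, using 2.7(a). The marginals on $Y$ do not change, so 3.2(2) gives a generic obeying $P$. In it, there is a hit at $n+l$ with $\mu^{z_l}$-probability greater than $1-\delta$.

*Case 5: null.* Choose a finite set $C$ such that every union of at most $2^n$ cylinders of length $2n$ is $U_{n,m}$ for some $m\in C$. Put $N=|C|$, and choose $L$ with $\sqrt{2^{-L}\log_2N}\le\varepsilon/4$.

Let $\rho_0$ make $(i,n)$ uniform on $C$ and give each $\xi\in u$ of type ran $L$ new uniform nodes, all independently. Its costs are $0$. Regard it as a step to tolerance $\varepsilon'=\varepsilon/(4N)$. By 3.2(1), take $G$ which uses this step and obeys $P$ with all thresholds divided by $N$.

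Choose a further step $\rho_1$ of $G$, and functions $f_z$ of the nodes of $S_i$ in $\rho_0\otimes\rho_1$, such that $f_z=F(\bar r)\restriction2n$ with $\mu^z$-probability greater than $1-\delta$. Let $\tau\in C$ code $\bigcup_{z\in Z_P}[f_z]$. Obtain $\tilde\rho$ from $\rho_0\otimes\rho_1$ by giving $(i,n)$ the value $\tau$.

We claim that the costs of $\tilde\rho$ for $\xi\in u$ are at most $\varepsilon/2$. If $i\notin S_\xi$, the cost is at most $\varepsilon'$. For type ed it is at most $N\varepsilon'$, by summing over the values of $\tau$.

Let $\xi$ have type ran with $i\in S_\xi$. Then $\xi\notin S_i$ by 1.4(3). Let $m_s\in{}^L2$ be the strings appended by $\rho_0$, and let $X$ be the family of strings appended by $\rho_1$. Let $O$ be the observation without the node $(i,n)$. The family $\bar m=\langle m_s\rangle_s$ is uniform and independent of $(X,O,\tau)$.

Independently of $\bar m$, couple $X$ with a uniform $X^*$ independent of $O$, so that $X\ne X^*$ with probability at most $\varepsilon'$. Given $(O,\tau)$, the entropy of $X^*$ falls short of its maximum by at most $\log_2N$.

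Adding a common element of the group ${}^L2$ to all the $m_s$ partitions $X^*$ into $2^L$ subfamilies of the form $\langle X^*_{s^\frown m_s}\rangle_s$. By subadditivity of entropy, the mean shortfall of such a subfamily is at most $2^{-L}\log_2N$. Pinsker's inequality bounds distance by the square root of relative entropy. So the cost is at most $\varepsilon'+\varepsilon/4$, proving the claim.

Thus $\tilde\rho$ is a step from the frame of $P$, and we substitute it in $G$. Since $\tilde\rho\le N(\rho_0\otimes\rho_1)$, the new measures satisfy $\tilde\mu^z\le N\mu^z$. So the new generic obeys $P$. The law of the nodes of $S_i$ is unchanged, so there is a hit at $n$ with probability greater than $1-\delta$. $\square$

## §5 The c.c.c.

**5.1 Lemma.** The algebra of Baire sets modulo $\mathcal I$ satisfies the c.c.c.

Suppose $\langle B_\beta:\beta<\omega_1\rangle$ is an antichain. Removing from each set the earlier ones, we may assume that they are disjoint. We shall find a single probability measure giving too much mass to finitely many of them.

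The obstacle is this. A localizer has limited room, so it can serve many plans only if their random data agree for a long time. But then the data of one plan betray the noisy coordinates of another, and the costs become large.

We therefore hide such data among independent decoys. We first build the decoys from automorphic copies of one plan (5.2), and then replace the copies by plans belonging to different $\beta$ (5.3, 5.4). The replacement must itself be hidden from the coordinates of lower rank. So the construction goes in rounds of decreasing rank.

### 5.2 Construction

Fix $\beta$ and a countable $M\subseteq I$. Members of $M$ are called *root* coordinates.

We build plans $P_l$ for $l\le m$, with history sets $Z_l$ and subsets $Y_l\subseteq Z_l$ of *regular* histories. We also choose countable sets $A_l\supseteq M$ carrying $P_l$, and positive integers $R_l$. Put $T_l=R_1\times\dots\times R_l$, so that $T_0$ is a singleton. The plan $P_l$ will have room $|T_l|$.

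Let $P_0,\nu,\delta$ be as in (2) for $B_\beta$. Let $Y_0=\{z_\emptyset{}^\frown t:t\in\mathrm{supp}\,\nu\}$, and let $A_0$ include the support of $B_\beta$.

*Rounds.* A round starting at time $i$ has a bound $\gamma_i$ and a starting plan $P_i^-$, whose active coordinates have rank below $\gamma_i$. Initially $\gamma_0=\gamma_*$ and $P_0^-=P_0$.

The round has one *move* for each subset $U$ of the set of noisy non-root coordinates in the frame of $P_i^-$. These subsets are taken in order of nondecreasing size. The first move is applied to $P_i^-$ with its tolerance and thresholds halved. Each later move is applied to the preceding plan.

Let the round end at time $i'$. If $P_i^-$ had no active coordinates, stop and put $m=i'$. Otherwise let $\gamma_{i'}$ be the largest rank of an active coordinate of $P_i^-$. The active coordinates of $P_{i'}$ of this rank are *frozen at time $i'$*. Obtain $P_{i'}^-$ by making them inactive and dividing the remaining thresholds by
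$$C_{i'}=|Y_{i'}|^{|T_{i'}|}.$$
Moves will not raise the largest active rank. So the bounds decrease, the construction stops, and every active coordinate is eventually frozen.

*Move $l$.* Suppose the move belongs to the round starting at $i$, has the set $U$, and is applied to $P$. Choose $R_l$ so large that
$$e_l=|T_{l-1}|\sqrt{|Y_{l-1}|/R_l}$$
is less than $2^{-l-3}$ times each tolerance used so far, and less than $2^{-l-3}$ times each threshold $\zeta_n$ used so far with $n$ below the greatest trunk length so far. We also demand $R_1>|Y_0|/\delta$.

A root localizer is *blind* at this move if it has rank below $\gamma_i$ and lies in $S_\xi$ for all $\xi\in U$. Let $J$ be the union of the sets $S_b$ for blind $b$.

By 1.5, choose automorphisms $\pi_w$ for $w\in T_l$, fixing $M$ pointwise, with the following properties.

- For $w$ with the same parent $w\restriction(l-1)$, the maps $\pi_w$ agree on $A_{l-1}\cap(M\cup J)$, and the copies $\pi_wA_{l-1}$ are freely amalgamated over the image of this set.
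- The amalgams belonging to different parents are freely amalgamated over $M$.

An *heir function* for move $l$ is a map $\eta_l:T_{l-1}\to R_l$. A sequence $w$ is an *heir at move $l$* if its $l$-th entry is $\eta_l(w\restriction(l-1))$. For $\bar\eta=\langle\eta_{i+1},\dots,\eta_l\rangle$ and a root localizer $b$, put
$$H_b(\bar\eta)=\{w\in T_l: w\text{ is an heir at each of the moves }i+1,\dots,l\text{ at which }b\text{ is not blind}\}.$$
The *advice* of any localizer $a$ is the sequence of the sets $H_b(\bar\eta)$, for root localizers $b\in S_a\cup\{a\}$.

Define a plan $P'$. Its frame, active coordinates and trunks are those of the copies $\pi_wP$, taken together. It has a history $(z,\bar\eta)$ for each $z\in Z_{l-1}$ and each $\bar\eta$. For $j\in A_{l-1}$, the value of this history at $\pi_wj$ is $z(j)$, paired with the advice if $j$ is a localizer. Elsewhere its values are trivial.

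A requirement $(z,F,\bar\zeta)$ of $P$ at $k$ gives the requirements $((z,\bar\eta),\pi_wF,\bar\zeta)$ at $\pi_wk$. If $k$ is a root localizer, we take only those with $w\in H_k(\bar\eta)$.

Loads grow by a factor of at most $|T_{l-1}|$. Indeed, a root localizer which is not blind serves at most one child of each parent. For a blind localizer, or one in $J$, all children give the same requirements. So $P'$ is a plan.

By 3.2(3), extend $P'$ by a step $\rho_l$ to a plan $P_l$ with room $|T_l|$, without raising the largest active rank. Let $A_l$ include all the $\pi_wA_{l-1}$. For $t\in\mathrm{supp}\rho_l$, call $(z,\bar\eta,t)=(z,\bar\eta)^\frown t$ a *successor* of $z$. Let $Y_l$ be the set of successors of members of $Y_{l-1}$.

This completes the construction. It has two properties which we shall use.

**(A)** Suppose $w$ is an heir at all the moves of $\bar\eta$. Then $\pi_w$ carries the trunks and requirements of $P$ at $z$ into those of $P_l$ at $(z,\bar\eta,t)$. It carries the facts supported in $A_{l-1}$ which $P$ forces to facts forced by $P_l$, with $\mu^z$ read as $\mathbb E_{t\sim\rho_l}\,\mu^{(z,\bar\eta,t)}$.

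To see this, apply 3.3 to $\pi_wP$ and $P'$, with a constant step and $z^*=(z,\bar\eta)$. Then apply 3.2(3).

**(B)** For $j\in A_{l-1}$, the value of $(z,\bar\eta,t)$ at $\pi_wj$ is determined by $z(j)$ and the *piece* of $\pi_wj$. The piece of a basic coordinate is the restriction of $t$ to its nodes. The piece of a localizer $a$ is its advice together with the restriction of $t$ to the nodes it reads. The new label of $a$ determines its old label and its piece. Its piece determines the pieces of all members of $S_a$.

### 5.3 Choosing the members

For $v\in T_m$, let $\sigma_{v,l}=\pi_{v\restriction l}\circ\dots\circ\pi_{v\restriction1}$, and write $j^{v,l}=\sigma_{v,l}(j)$. The *$v$-th view* of the construction is obtained by applying $\sigma_{v,l}^{-1}$ to the objects of time $l$. It consists of plans $P_{v,l}$ and $P^-_{v,i}$, and increasing sets $A_{v,l}$, with $P_{v,0}=P_0$. Let $u_v$ be the finite set of coordinates in its last frame.

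Let $E$ consist of all $j^{v,l}$ with $v\in T_m$, $j\in u_v$ and $l\le m$, together with finitely many root coordinates chosen as follows.

- If two of the coordinates $j^{v,l}$ have a root coordinate between them in some $<_\theta$, include one such root coordinate.
- For each localizer $a$ among the $j^{v,l}$, include enough root localizers $b\in S_a$ that the sets $H_b$ with $b\in E\cap M\cap(S_a\cup\{a\})$ determine all its advice. This is possible because there are only finitely many patterns of blindness.

The *pattern* of the construction consists of $E\cap M$ and the following finite data, taken up to a bijection of $E$ fixing $E\cap M$:

- the types, the sets $K_j$, the orders on $E$, and the maps $j\mapsto j^{v,l}$;
- $\delta$, the numbers $R_l$, the rounds, the sets $U$, the frames and the blocks;
- enumerations of the $Z_l$, with the subsets $Y_l$, the successor operation and the values of the histories on $E$, labels being coded by integers;
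- the trunks, the times of freezing, and the moves at which each member of $E\cap M$ is blind.

Carry out the construction for each $\beta$ with a set $M_\beta$. Let the $M_\beta$ form an increasing continuous chain, with $E_\beta\subseteq M_{\beta+1}$. By Fodor's lemma, uncountably many $\beta$ have the same pattern. We identify their finite data, and choose distinct such $\beta_v$ for $v\in T_m$.

From now on, *member $v$* is the $v$-th view of the construction for $\beta_v$, and $u_v,A_{v,l},P_{v,l}$ refer to it. We write $z_v(j)$ for the value at $j$ of the history $z$ in member $v$.

The sets $u_v$ form a $\Delta$-system. Let $u_\cap$ be its root and $u^*$ its union. The coordinates in $(u_v\setminus u_\cap)\cap A_{v,0}$ are called *public in $v$*.

### 5.4 The combined plan

We define a plan $Q$. Its frame is the union of the last frames of the members, with one more node for each localizer in $u^*$. Its tolerance is a quarter of the least tolerance used.

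Let $z\in Z_m$, and let $\bar x=\langle x_w:w\in T_m\rangle$ be a sequence of regular histories. Define $o(j)$ as follows. It is $z(j)$ if $j\in u_\cap$. It is the value of $x_w$ at $j$ in member $w$ if $j$ is public in $w$. Otherwise it is zero, or a string of zeros.

The history $[z,\bar x]$ gives a basic $j$ the string $o(j)$. It gives a localizer $a\in u^*$ the label
$$\bigl(o(a),\ \langle o(j):j\in S_a\text{ public in some member}\rangle\bigr).$$
It gives all other localizers a fixed label.

The history $[z,\bar x]_v$ is defined in the same way, with two changes. First, $o(j)=z_v(j)$ for every $j\in u_v$. Second, in the label of $a$, the entry for a coordinate $j$ public in $v$ is $\varphi_{a,j}(z_v(a))$.

Here $\varphi_{a,j}$ is a fixed function, chosen so that this entry equals $z_v(j)$ whenever $z$ is regular and $a\in A_{v,0}$. Such a function exists by (B) and the form of $Y_0$. So $[z,\bar x]_v$ does not depend on $x_v$, and
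$$\text{if }x_v=z,\text{ then }[z,\bar x]\text{ and }[z,\bar x]_v\text{ agree on }A_{v,0}.\tag{3}$$

Let $Z_Q$ consist of all these histories. The active coordinates of $Q$ are the frozen coordinates of the members. Suppose $k$ is frozen in member $v$ at time $i$.

Its trunks are those of $P_{v,i}$. For a localizer they are computed from the time-$i$ label, which (B) recovers from $o(k)$. Where there is no such label, choose the trunk arbitrarily. On $u_\cap$ the members agree.

A requirement $(z,F,\bar\zeta)$ of $P_{v,i}$ at $k$ gives the requirements $([z',\bar x]_v,F,\bar\zeta)$ of $Q$. Here $\bar x$ is arbitrary, and $z'$ is obtained from $z$ by taking successors along heir functions $\eta_{i+1},\dots,\eta_m$ for which $v$ is always an heir.

We check the load at a localizer $k$. Fix its label. If $k\notin u_\cap$, only one $v$ is involved. If $k\in u_\cap$, then $k$ is never blind after time $i$. So its advice determines $v$ from $v\restriction i$, and at most $|T_i|$ members are involved.

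Given $v$, the label determines $z_v(k)$. By (B), the label and $z_v\restriction\mathrm{supp}F$ determine $[z',\bar x]_v\restriction\mathrm{supp}F$, since the label lists the public values of the other members in $S_k$. As $P_{v,i}$ has room $|T_i|$, $Q$ is a plan.

### 5.5 The experiments

Let a round start at time $i$. In the experiment $\mathcal E_i$, choose $\eta_l$ uniformly and $t_l$ with law $\rho_l$, independently for $i<l\le m$. At move $l$, $\bar\eta$ denotes the heir functions of its round up to $l$.

We also define *records* $x_w\in Y_l$ for $w\in T_l$. Each $x_w$ is the successor $(y,\bar\eta,t_l)$ of some $y\in Y_{l-1}$.

- If $l>i+1$ and $w$ is an heir at move $l$, then $y$ is the record of its parent. We call this *inheritance*.
- Otherwise $y$ is *fresh*, that is, uniform in $Y_{l-1}$ and independent of all other choices.

Let $\bar x$ be the sequence of final records. For $z\in Z_i$, let $z'\in Z_m$ be obtained by taking the successors determined by the same $\eta_l,t_l$.

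Let $\mathcal E_{i,v}$ be $\mathcal E_i$ conditioned on $v$ being an heir at all moves after $i$. In it, put $z^*=[z',\bar x]_v$.

**5.6 Observation.** Work in $\mathcal E_{i,v}$, and let $X\subseteq T_{l-1}\setminus\{v\restriction(l-1)\}$. Suppose a random variable depends on $\eta_l\restriction X$ only through inheritance. Cancel inheritance from $X$ at move $l$, using fresh histories instead. Then the law of the variable changes by distance at most $e_l$. Moreover, the old law is at most $|Y_{l-1}|^{|T_{l-1}|}$ times the new one.

*Proof.* Fix all other choices. For one parent with record $y$, the $R_l$ children receive independent uniform histories, except that a uniformly chosen child receives $y$. Relative to the fully independent law, the density is $|Y_{l-1}|/R_l$ times the number of children receiving $y$. This density is at most $|Y_{l-1}|$, has mean $1$, and has variance at most $|Y_{l-1}|/R_l$. Add the distances, and multiply the densities, over $X$. $\square$

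**5.7 Claim.** In $\mathcal E_{i,v}$ there is an assignment $t$ whose law is a step from the frame of $P^-_{v,i}$ to that of $Q$, and for which 3.3(a)–(c) hold with $A=A_{v,i}$.

*Proof.* Define $t$ on the new nodes as follows.

- A basic $j\in u_v\cap A_{v,i}$ receives its pieces in member $v$ at the moves after $i$.
- A basic $j$ which is public in another member receives values producing the string $o(j)$.
- The last node of a localizer $a\in u^*\cap A_{v,i}$ receives a code for its pieces in member $v$ after time $i$, and for the values $o(j)$ with $j\in S_a\cup\{a\}$ public in other members.
- All other nodes receive $0$, or the zero function.

This does not depend on $z$. Clause (a) follows from (B). Clauses (b) and (c) follow from (A) and the definition of $Q$.

It remains to bound the cost for a noisy $\xi$ in the frame of $P^-_{v,i}$. Let $\varepsilon$ be the tolerance of that frame, and write $\xi_l=\xi^{v,l}$. Because the tolerance was halved,
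$$\sum_{l>i}c_{\xi_l}(\rho_l)\le\varepsilon/2.\tag{4}$$

By 1.4(1), the observation for $\xi$ is determined by two kinds of data. The first consists of the pieces in member $v$ of coordinates in $S_\xi$. The second consists of the values $o(j)$ for $j\in S_\xi$ public in some $w\ne v$.

By the choice of $E$, all advice in these data is determined by sets $H_b$, where $b\in S_\xi$ is a root localizer of member $v$. Data of the first kind use $t_l$ only on the nodes of $S_{\xi_l}$.

A value $o(j)$ of the second kind is determined by the last fresh history on the branch $w$, and the pieces of $j^{w,l}$ from that move on. Call such a piece *harmless* if $j^{w,l}\in S_{\xi_l}$ in the common pattern. A harmless piece also uses $t_l$ only on the nodes of $S_{\xi_l}$.

If $\xi$ is a root coordinate, all these pieces are harmless, since the automorphisms fix $\xi$. Assume it is not. For $\theta\in K_\xi$, no root coordinate lies $<_\theta$-between $\xi_l$ and $j^{w,l}$. Otherwise there would be such a coordinate in $E\cap M$, common to all members. It would lie between $\xi$ and $j$, contradicting $j\in S_\xi$.

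There are three possibilities for the move $l$.

1. $w\restriction l=v\restriction l$. Then the piece does not occur in the final record of $w$, since $w$ is not an heir at the move where it leaves $v$.

2. $w\restriction(l-1)\ne v\restriction(l-1)$. Then the piece is harmless, by free amalgamation over the root.

3. $w$ leaves $v$ at move $l$. Let $U$ be the set of this move, and let $\xi'$ be the image of $\xi$ at the start of its round. If $\xi'\in U$, every blind localizer lies in $S_{\xi_l}$, so $J\subseteq S_{\xi_l}$. Free amalgamation again shows that the piece is harmless.

What remains is possibility 3 with $\xi'\notin U$. Let $l'>l$ be the move of the same round with the set $U\cup\{\xi'\}$. Let $X$ consist of the elements of $T_{l'-1}$ which leave $v$ at move $l$.

No set $H_b$ with $b\in S_\xi$ depends on $\eta_{l'}\restriction X$. Indeed, if $b$ is blind at $l$, it is also blind at $l'$. If it is not blind at $l$, then for the rest of this round $H_b$ contains no extension of an element of $X$. In later rounds $\eta_{l'}$ plays no part in the advice.

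So 5.6 lets us cancel inheritance from $X$ at move $l'$. This removes the offending pieces from all final records.

Make these cancellations for all such $l$. Each $l'$ is used at most once. So the joint law of the observation and the nodes of $\xi$ changes by at most $\sum_{l'>i}e_{l'}\le\varepsilon/8$.

After the cancellations, the observation is a function of the restrictions of the $t_l$ to the nodes of $S_{\xi_l}$, and of randomness independent of the $t_l$. By (4) and 2.2, the original cost is at most $3\varepsilon/4$. The tolerance of $Q$ is at most $\varepsilon/4$, so we have a step. $\square$

**5.8 Claim.** Let a round start at time $i$, and let $v\in T_m$. Every fact supported in $A_{v,i}$ which $P^-_{v,i}$ forces is forced by $Q$, with $\mu^z$ read as the mean of $\mu^{z^*}$ in $\mathcal E_{i,v}$.

*Proof.* We use downward induction on the rounds. By 3.3 and 5.7, only 3.3(d) needs checking. In the last round there are no active coordinates, so it is vacuous.

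Otherwise, let the next round start at $i'$, and let $\gamma$ be its bound in member $v$. Fix a requirement $(z,F,\bar\zeta)$ of $P^-_{v,i}$ at $k$, and a level $n$ as in 3.3(d). Then $\mathrm{rk}(k)\le\gamma$, so $F$ involves only ranks below $\gamma$.

Condition $\mathcal E_{i,v}$ on its choices up to time $i'$. They take $z$ to some $y\in Z_{i'}$. The record of $v$ is irrelevant to $z^*$. Apart from that record, the rest of the experiment differs from $\mathcal E_{i',v}$ only by inheritance at move $i'+1$.

At that move $U=\emptyset$, so every root localizer of rank below $\gamma$ is blind. Hence the values of $z^*$ at ranks below $\gamma$ involve no advice depending on $\eta_{i'+1}$. For coordinates of other members this uses the choice of $E$. By 5.6:

$(\ddagger)$ on ranks below $\gamma$, the conditional law of $z^*$ is within $e_{i'+1}$ of the law of $y^*$ in $\mathcal E_{i',v}$, and is at most $C_{i'}$ times that law.

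Suppose first that $n$ is below the trunk length of $k$ in $P_{v,i'}$. Let $B_y$ be the event that $F(n)$ is missed by the value $\mathrm{tr}_k(y)(n)$. The thresholds were halved at the start of the round. So by (A), $P_{v,i'}$ forces
$$\mathbb E_y\,\mu^y(B_y)\le\zeta_n/2.$$
This fact involves only ranks below $\gamma$. By 3.2(2), it is therefore forced by $P^-_{v,i'}$. By the induction hypothesis and $(\ddagger)$, $Q$ forces
$$\mathbb E\,\mu^{z^*}(\mathrm{miss}_k(F,n))\le\zeta_n/2+e_{i'+1}<\zeta_n.$$

Suppose next that $n$ is at least that trunk length. Since $n<\ell^Q_k$, the coordinate $k$ was not frozen at $i'$, so $\mathrm{rk}(k)<\gamma$. For each $y$, the plan $P^-_{v,i'}$ has the requirement $(y,F,\bar\zeta/(2C_{i'}))$. Thus it forces
$$\mu^y(\mathrm{miss}_k(F,n))\le\zeta_n/(2C_{i'}).$$
The induction hypothesis and the density bound in $(\ddagger)$ give the bound $\zeta_n/2$. $\square$

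**Proof of 5.1.** Fix a generic obeying $Q$. Choose $z\in Y_0$ according to $\nu$, and independently run $\mathcal E_0$. Consider the probability measure
$$\bar\mu=\mathbb E\,\mu^{[z',\bar x]}.$$
At move 1 every root localizer is blind and there is no inheritance. So $[z',\bar x]$ is independent of $\eta_1$.

For $c<R_1$, let $B^c$ be the union of the $B_{\beta_v}$ for those $v$ with first entry $c$. These sets are disjoint. To estimate $\bar\mu(B^c)$, we may condition on $\eta_1$ having the value $c$.

Let $v$ be the element of $T_m$ which is an heir at every move. With probability $1/|Y_0|$, the fresh history given to $v\restriction1$ equals $z$. This event is independent of $v$ and $[z',\bar x]_v$. When it occurs we have $x_v=z'$, so (3) applies.

By (2) and 5.8 for $i=0$, we obtain $\bar\mu(B^c)\ge\delta/|Y_0|$. Summing over $c$ gives $1\ge R_1\delta/|Y_0|$, contrary to the choice of $R_1$. $\square$

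**Proof of 1.6.** By 5.1, $\mathbb P$ is a c.c.c. $\sigma$-complete algebra, and it has the required size. Its generic determines a point $\bar r$. By induction on Baire sets, $\bar r$ belongs exactly to the sets in the generic filter.

Each digit of a name for a real is decided on a countable partition into Baire sets. This gives (a). Clause (b) is 4.1. $\square$

## §6 On Cichoń's diagram

We use the following results from [BS]. The first two are due to Miller and are stated there in Theorem 1.1(3). The last two are Lemma 4.1 there.

(i) A union of fewer than $\mathrm{cov}(\mathcal M)$ closed null sets is null.

(ii) There are $\mathrm{non}(\mathcal M)$ null sets such that every closed null set is contained in one of them.

(iii) A null set of size less than $\mathfrak b$ is covered by countably many closed null sets.

(iv) Every null set is covered by $\mathfrak d$ closed null sets.

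**6.1 Proof of 0.1(2).** Let $X$ be a non-null set of size less than $\mathfrak b$. It is a union of $\mathrm{cov}(\mathcal N)$ null sets. By (iii), it is covered by $\mathrm{cov}(\mathcal N)$ closed null sets. By (i), $\mathrm{cov}(\mathcal M)\le\mathrm{cov}(\mathcal N)$.

Now assume $\mathfrak d<\mathrm{cov}(\mathcal N)$, and let $\mathcal A$ be a family as in (ii). Take a cofinal subset of $[\mathcal A]^{\le\mathfrak d}$. For each of its members, choose a point outside the union of that member. By (iv), no null set contains all the chosen points. So $\mathrm{non}(\mathcal N)$ is at most the cofinality of $[\mathrm{non}(\mathcal M)]^{\le\mathfrak d}$. $\square$

**6.2 Proof of 0.1(1).** After adding $\lambda$ Cohen reals we may assume $2^{\aleph_0}=\lambda$. Let $\Theta$ be the set of assigned cardinals. Write $b,d,c_M,n_M,c_N,n_N$ for the values assigned to $\mathfrak b,\mathfrak d,\mathrm{cov}(\mathcal M),\mathrm{non}(\mathcal M),\mathrm{cov}(\mathcal N),\mathrm{non}(\mathcal N)$. Intervals are taken in $\Theta$.

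Consider a pair of dual types, with assigned values $\kappa\le\kappa'$. Let $T$ be the type for which we want $\mathfrak b(T)=\kappa$ and $\mathfrak d(T)=\kappa'$. Put
$$\mathcal K_T=\{[\kappa,\kappa']\},\qquad \mathcal K_{T^\perp}=\{\{\theta\}:\theta\in[\kappa,\kappa']\}.$$

We check Hypothesis 1.2. Clauses (a) and (c) are immediate, with $D=[b,d]$. So is (b) for type unb. It remains to check (b) for type eq, and (d).

*Case 1: $n_M\le c_M$.* A member of $\mathcal K_{\rm eq}$ is $\{\theta\}$ with $n_M\le\theta\le c_M$. By the arrows, $\theta\in D$ and $\theta\in[c_N,n_N]$. The only members of $\mathcal K_{\rm ed}$ and $\mathcal K_{\rm ran}$ are $[n_M,c_M]$ and $[c_N,n_N]$. So (b) and (d) hold.

*Case 2: $c_M<n_M$.* The only member of $\mathcal K_{\rm eq}$ is $K=[c_M,n_M]$. It meets $D$ at $\max\{b,c_M\}$, and it includes every member of $\mathcal K_{\rm ed}$. If $n_N\le c_N$, the arrows show that it also includes every member of $\mathcal K_{\rm ran}$.

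If $c_N<n_N$, the only member of $\mathcal K_{\rm ran}$ is $K'=[c_N,n_N]$. There are three possibilities.

- If $n_N<b$, then $n_N\le n_M$, and $(*)_1$ gives $c_M\le c_N$. So $K'\subseteq K$.
- If $d<c_N$, then $c_M\le c_N$, and $(*)_2$ gives $n_N\le n_M$. So $K'\subseteq K$.
- Otherwise $\max\{b,c_M,c_N\}\in K\cap K'\cap D$.

Thus Hypothesis 1.2 holds.

Let $I_0$ consist of the triples $i=(T,K,s)$ with $K\in\mathcal K_T$ and $s\in\prod_{\theta\in K}\theta$. Extend $s$ by $0$ to all of $\Theta$. Put $j<_\theta i$ iff $s_j(\theta)<s_i(\theta)$, and let $\mathrm{rk}(i)=s_i(\theta_*)$, with $\gamma_*=\theta_*$. Force as in 1.6. The continuum remains $\lambda$.

Fix a type $T$ and $K\in\mathcal K_T$. There are $\max K$ coordinates $i=(T,K,s)$. By regularity, every subset of $I_0$ of size less than $\min K$ is contained in $S_i$ for one of them. By 1.6 and the c.c.c., the extension satisfies
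$$\mathfrak d(T)\le\max K\qquad\text{and}\qquad\mathfrak b(T)\ge\min K.$$

For a dual pair as above, this gives $\mathfrak b(T)\ge\kappa$ and $\mathfrak d(T)\le\kappa'$. Applied to $T^\perp$ with $\{\kappa\}$ and with $\{\kappa'\}$, it gives
$$\mathfrak b(T)=\mathfrak d(T^\perp)\le\kappa,\qquad \mathfrak d(T)=\mathfrak b(T^\perp)\ge\kappa'.$$
So the eight independent entries have their assigned values. The two equations give the remaining ones. $\square$

**6.3 Proof of 0.2.** If $\mathfrak d<\mathrm{cov}(\mathcal N)$, then $\mathfrak d<\mathrm{non}(\mathcal M)$. For regular $\kappa>\theta$, the cofinality of $[\kappa]^{\le\theta}$ is $\kappa$ when $\kappa<\aleph_\omega$. The same holds for all regular $\kappa>\theta$ in a c.c.c. extension of a model of GCH. So parts 1 and 2 follow from 0.1.

For part 3, the arrows order the six middle entries as the zigzag
$$\mathrm{cov}(\mathcal N)<\mathrm{non}(\mathcal M)>\mathfrak b<\mathfrak d>\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal N).$$
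Its linear extensions correspond to the alternating permutations of six elements, of which there are 61. Condition $(*)_1$ excludes exactly the two beginning with
$$\mathrm{cov}(\mathcal N)<\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal N)<\mathfrak b.$$
Condition $(*)_2$ excludes exactly their two duals. $\square$

**6.4 Discussion.** Singular values of the ten entries are not treated here. For regular values one question remains: can $(*)_2$ fail in a model where $[\mathrm{non}(\mathcal M)]^{\le\mathfrak d}$ has cofinality greater than $\mathrm{non}(\mathcal M)$? We do not know.
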